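\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\fp}{\mathbb{F}_p}
\newcommand{\fpb}{\overline{\mathbb{F}}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Traces of Frobenius modulo $p$]{Hypergeometric functions over $\fp$ and traces of Frobenius modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Frobenius $p$-adically as a parameter runs over the prime field $\fp$ and $p\to\infty$. Greene's hypergeometric functions with trivial lower characters, of any rank, satisfy no congruence of bounded degree on a positive proportion of $\fp$ unless the corresponding classical series are algebraically dependent. For every smooth projective family over $\Q$ with connected monodromy, a congruence of bounded degree among the coefficients of the Frobenius polynomial, modulo any power of $p$, holds either for all fibres over $\fp$ or for a proportion $o(1)$ of them. With no hypothesis on the monodromy, almost all fibres over $\fp$ have the generic Newton polygon.
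\end{abstract}

\maketitle

\section{Introduction and Statement of Main Results}

Let $p$ be an odd prime. We regard the characters of $\fp^\times$ as functions on $\fp$ with values in $\Z_p$ which vanish at $0$. Write $\varepsilon$ for the trivial character and $\omega$ for the Teichm\"uller character. Following Greene \cite{Gr}, put $\binom{A}{B}=\frac{B(-1)}{p}\sum_xA(x)\overline B(1-x)$ and
\[
{}_nF_{n-1}\left(\begin{matrix}A_1,&A_2,&\dots,&A_n\\&\varepsilon,&\dots,&\varepsilon\end{matrix}\,\bigg|\,t\right)
=\frac{p}{p-1}\sum_\chi\binom{A_1\chi}{\chi}\cdots\binom{A_n\chi}{\chi}\chi(t).
\]
Let $\alpha=(\alpha_1,\dots,\alpha_n)$ be a tuple of rational numbers in $(0,1)$ whose denominators divide $p-1$. Take $A_i=\omega^{-(p-1)\alpha_i}$, and let $H_\alpha(t)\in\Z_p$ be $(-p)^{n-1}$ times the function above. Its classical counterpart is
\[
f_\alpha(t)=\sum_{j\ge0}\frac{(\alpha_1)_j\cdots(\alpha_n)_j}{j!^n}\,t^j .
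\]

For $\alpha=(\frac1{12},\frac5{12})$, Fuselier \cite{Fu} identified $H_\alpha(t)$, up to a fourth root of unity, with the trace of Frobenius of an elliptic curve of $j$-invariant $1728/t$. She then expressed level one Hecke traces through its moments. The link is that the number of $t$ with a given trace is essentially a class number. In particular, this $H_\alpha$ lies in a given residue class modulo $p$ for only $O(p^{1/2+\epsilon})$ values of $t$.

In higher rank there is no such formula. The distribution of Frobenius over $\fp$ is well understood at the infinite place and at primes $\ell\ne p$. At $p$ itself, a congruence on Frobenius cuts out a divisor of degree proportional to $p$, and such a divisor can contain every $\fp$-point. Our results address this case. The first is an analogue over $\fp$ of the Siegel--Shidlovskii theorem.

\begin{theorem}\label{thmA}
Fix tuples $\alpha^{(1)},\dots,\alpha^{(r)}$, of any lengths, with common denominator $N$. Denote the associated functions by $H_i$ and $f_i$, and let $p\to\infty$ through primes $p\equiv1\pmod N$. The following are equivalent.
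\begin{enumerate}
\item[(a)] The series $f_1,\dots,f_r$ are algebraically independent over $\Q(t)$.
\item[(b)] For every fixed $n$, uniformly in nonzero $F\in\fp[t,z_1,\dots,z_r]$ of degree at most $n$,
\[
\#\{t\in\fp: F(t,H_1(t),\dots,H_r(t))\equiv0 \bmod p\}=o(p).
\]
\end{enumerate}
\end{theorem}

The method is not confined to hypergeometric functions. Let $S$ be a smooth quasi-projective scheme over $\Z[1/N]$ such that $S_\C$ is connected of dimension $d\ge1$. By a \emph{family} we mean a smooth projective morphism $X\to S$ of pure relative dimension. Fix $w\ge0$. For $s\in S(\fp)$, define integers $a_i(s)$ by
\[
\det\bigl(1-Z\,\mathrm{Frob}_p\mid H^w(X_s\otimes\fpb,\Q_\ell)\bigr)=\sum_{i=0}^r(-1)^ia_i(s)Z^i .
\]
The \emph{monodromy group} is the Zariski closure of the image of $\pi_1(S(\C))$ acting on $H^w$. Our main result is a zero--one law.

\begin{theorem}\label{thmB}
Suppose that the monodromy group is connected, and fix $n$. If $F\in\Z_p[z_1,\dots,z_r]$ has degree at most $n$, then
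\[
v_p\bigl(F(a_1(s),\dots,a_r(s))\bigr)=\min_{s'\in S(\fp)}v_p\bigl(F(a_1(s'),\dots,a_r(s'))\bigr)
\]
for all but $o(p^d)$ points $s\in S(\fp)$, uniformly in $F$ as $p\to\infty$.
\end{theorem}

So a congruence modulo any power of $p$ which fails for one fibre over $\fp$ fails for almost all of them. Connectedness is needed, as the family $y^2=s$ shows. Without it the same law holds on each of boundedly many Chebotarev sets (Proposition \ref{valuation}). Our third result needs no hypothesis on the monodromy.

\begin{theorem}\label{thmC}
For every family $X\to S$ and every $w$, all but $o(p^d)$ of the fibres over $S(\fp)$ have the same Newton polygon in degree $w$ as the generic fibre in characteristic $p$.
\end{theorem}

The generic fibre need not be ordinary, and its polygon may depend on $p$.

These theorems exclude concentration on algebraic conditions. They do not assert equidistribution modulo $p$, and the proofs give no explicit rate for the $o(\cdot)$ terms.

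Section \ref{hist1} reviews earlier work. Section \ref{prelim} contains the counting argument on which everything rests, and Section \ref{proofA} applies it to prove Theorem \ref{thmA}. After recalling facts about families in Section \ref{hist2}, we prove Theorems \ref{thmB} and \ref{thmC} in Sections \ref{proofB} and \ref{proofC}. Section \ref{cors} gives consequences for point counts. For example, the order of the Jacobian of a hyperelliptic curve of fixed genus over $\fp$ is almost always prime to $p$.

\section{Recent History: Values of Hypergeometric Functions}\label{hist1}

Trace formulas like Fuselier's have been extended to other arithmetic triangle groups by Hoffman, Li, Long and Tu \cite{HLLT}. Ono, Saad and Saikia \cite{OSS} used class numbers to find the real limiting distributions of certain ${}_2F_1$ and ${}_3F_2$ functions. For general families, Deligne's equidistribution theorem \cite{De2} describes the real distribution of Frobenius, and Kowalski's large sieve \cite{Ko} exploits its distribution modulo small primes $\ell\neq p$. Neither controls the residue modulo $p$ of an integer of size $p^{3/2}$, such as the trace on $H^3$ of a threefold.

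Our counting argument is a form of Stepanov's method \cite{St}. Mit'kin \cite{Mi} and Heath-Brown \cite{HB} used this method to bound the number of roots in $\fp$ of the truncated logarithm. Ghosh and Ward \cite{GW} treated truncations of several other special functions. These arguments require a proof, for the function at hand, that an auxiliary polynomial is nonzero.

We avoid that step by working modulo all relations of bounded degree, whatever they may be. What remains is to show that one fibre of the resulting algebra of solutions is an integral domain. The same point arises in Andr\'e's treatment of the Siegel--Shidlovskii theorem \cite{An}, and Lemma \ref{domain} uses his idea.

For the implication (b)$\Rightarrow$(a) in Theorem \ref{thmA} we need the following result.

\begin{theorem}[Adamczewski, Bell and Delaygue \cite{ABD}]\label{abd}
Let $f_1,\dots,f_r\in1+t\Q[[t]]$. Suppose that, for infinitely many $p$, each $f_i$ is $p$-integral and satisfies $f_i(t)\equiv P_i(t)f_i(t^p)\pmod p$ for a polynomial $P_i$ of degree less than $p$. If the $f_i$ are algebraically dependent over $\Q(t)$, then $\prod f_i^{m_i}\in\Q(t)$ for some integers $m_i$, not all zero.
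\end{theorem}

\section{Preliminaries on Differential Equations Modulo $p$}\label{prelim}

Let $T$ be a smooth affine scheme over $\Z[1/N]$ with an \'etale map $x=(x_1,\dots,x_d)\colon T\to\mathbb A^d$. Put $\partial_i=\partial/\partial x_i$. Let $\Gamma$ be a finite group of automorphisms of $T$ which fix $x$. We enlarge $N$ whenever convenient. We may thus choose a smooth projective compactification $\overline T$ such that $D=\overline T\setminus T$ is a relative normal crossings divisor and $x$ extends to a morphism $\overline T\to\mathbb P^d$.

Let $L$ be a number field, and let $T_0$ be a component of $T\otimes\OO_L[1/N]$ with geometrically integral fibres. Denote its coordinate ring by $\OO$. For each $p\nmid N$, fix an embedding of $\OO_L$ in $W=W(\fpb)$. The \emph{degree} of an element of $\OO\otimes W/p^m$ is the least $e\ge0$ for which it has poles of order at most $e$ along $D$.

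The $p$-adic completion of $T$ has a unique lift $\sigma_0$ of Frobenius with $x_i\mapsto x_i^p$. It commutes with $\Gamma$, and we extend it $W$-\emph{linearly}. A \emph{twisted Frobenius} is a map $\sigma=g^{-1}\sigma_0$, with $g\in\Gamma$, which preserves the component $T_0$. Writing $\sigma$ also for pullback of functions, we have
\begin{equation}\label{chain}
\partial_i\sigma(a)=p\,x_i^{p-1}\sigma(\partial_ia).
\end{equation}
Let $\Fix(\sigma)\subset T_0(\fpb)$ be the set of fixed points. Their coordinates $x_i$ lie in $\fp$. Every point of $T_0(\fpb)$ has a unique lift to $T_0(W)$ with Teichm\"uller coordinates, and $\sigma$ respects these lifts. We always evaluate $p$-adic functions at them.

\begin{lemma}\label{zeros}
There is a constant $C$, independent of $p$, such that every nonzero $h\in\OO\otimes\fpb$ of degree at most $e$ satisfies
\[
\sum_{z\in\Fix(\sigma)}\ord_zh\le Cep^{d-1}.
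\]
\end{lemma}

\begin{proof}
Let $Z$ be the closure of the zero divisor of $h$ on $T_0$, and let $H$ be the pullback to $\overline T$ of a hyperplane. Since $H$ is nef, the hypersurface $x_*Z$ has degree at most $e(D\cdot H^{d-1})$. Since $x$ is \'etale at $z$, this hypersurface has multiplicity at least $\ord_zh$ at $x(z)$. The multiplicities of a hypersurface at the points of $\fp^d$ sum to at most $p^{d-1}$ times its degree \cite{DKSS}. Finally, the fibres of $x$ on $T_0$ have bounded size.
\end{proof}

To prove that a quantity is $o(p^d)$, uniformly in some auxiliary data, it suffices to consider an arbitrary infinite sequence of primes with a choice of data for each, and to take the limit along a nonprincipal ultrafilter $\mathcal U$. Fix such a sequence, including a choice of $\sigma$ for each $p$. In what follows, ``almost all $p$'' refers to $\mathcal U$.

Let $k$ be the ultraproduct of the fields $\fpb$. It is algebraically closed of characteristic zero and contains $L$. Put $A=\OO\otimes k$ and $K=\Frac A$. Let $\Omega$ be the subring of the ultraproduct of the rings $\OO\otimes\fpb$ formed by sequences $(h_p)$ with $\deg h_p=O(p)$. It is a domain, stable under the $\partial_i$. We call $h\in\Omega$ \emph{sparse} if
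\[
\lim_{\mathcal U}\,p^{-d}\,\#\{z\in\Fix(\sigma):h_p(z)=0\}=0 .
\]

Elements of $A$ give sequences of bounded degree. So nonzero elements of $A$ are sparse, by Lemma \ref{zeros}. Make $\Omega$ an algebra over $A\otimes_kA$ by $a\otimes b\mapsto a\sigma(b)$. Here $\sigma(b)$ has degree $O(p)$, because $\sigma_0$ is the $p$th power map on functions defined over $\fp$. By \eqref{chain}, the $\partial_i$ kill the second factor. Let $I\subset A\otimes_kA$ be the ideal of the diagonal. Its elements vanish on $\Fix(\sigma)$.

A \emph{stable module} is a finitely generated $A\otimes_kA$-submodule $M\subset\Omega$ preserved by the $\partial_i$. Let $M_K$ be its localization at the nonzero elements of the second factor. Since $\Omega$ is a domain, $M$ embeds in $M_K$. Now $M_K$ is a coherent module with integrable connection on the smooth $K$-variety $T_{0,K}$, and hence is a vector bundle. The diagonal gives a $K$-point $\delta$ of $T_{0,K}$, and we set
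\[
M_\delta=M_K/IM_K .
\]
Taking the fibre at $\delta$ is an exact and faithful functor on connections. We will use the following observation twice.

\begin{quote}
$(*)$ If finitely many elements of $M$ have zero image in $M_\delta$, then there is a nonzero $c\in A$ such that, for almost all $p$, they vanish at every $z\in\Fix(\sigma)$ with $c(z)\ne0$.
\end{quote}
Indeed, multiplication by a suitable $\sigma(c)$ takes them into $IM$.

Suppose that $1\in M$. Let $M^j$ be the stable module generated by products of $j$ elements of $M$. Then $B=\bigcup_jM^j$ is the algebra generated by $M$, and $B_\delta=\bigcup_j(M^j)_\delta$ is a finitely generated $K$-algebra.

\begin{prop}\label{stepanov}
If the image of $h\in B$ is not a zero divisor in $B_\delta$, then $h$ is sparse.
\end{prop}

\begin{proof}
Replacing $M$ by a power, we may assume that $h\in M$. Fix $0<\epsilon<1$. The numbers $r_j=\dim_K(M^j)_\delta$ are positive, nondecreasing, and bounded by a polynomial in $j$. So we can fix $j$ with $r_j-r_{j-1}<\epsilon^dr_j$. By hypothesis, the space
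\[
Q=(M^j)_\delta\big/h\,(M^{j-1})_\delta
\]
has dimension $r_j-r_{j-1}$.

Choose $e_1,\dots,e_{r_j}\in M^j$ giving a basis of $(M^j)_\delta$. They are linearly independent over $A\otimes_kK$, since $(M^j)_K$ is a vector bundle. Let $b$ be a positive integer. The elements
\[
\sigma(x_1)^{J_1}\cdots\sigma(x_d)^{J_d}\,e_i\qquad(0\le J_1,\dots,J_d<b,\quad 1\le i\le r_j)
\]
are then linearly independent over the first factor $A$. They span a free $A$-module $P\subset M^j$ of rank $b^dr_j$.

Put $\mu=\lfloor b/\epsilon\rfloor$. List the multi-indices $J$ with $|J|<\mu$ in order of nondecreasing $|J|$. There are at most $\mu^d$ of them. We impose on $\Psi\in P$, one after another, the conditions that $\partial^J\Psi$ have zero image in $Q$. By the Leibniz rule, the elements satisfying all earlier conditions form an $A$-submodule, on which the next map $\Psi\mapsto\partial^J\Psi\in Q$ is $A$-linear. Each condition therefore lowers the rank by at most $\dim Q$. As $\mu^d\dim Q<b^dr_j$, some $\Psi\ne0$ satisfies them all.

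After clearing denominators, $(*)$ gives a nonzero $c\in A$ with the following property. For almost all $p$, the derivatives of $\Psi_p$ of order less than $\mu$ vanish on
\[
Z_p=\{z\in\Fix(\sigma):h_p(z)=0,\ c(z)\ne0\}.
\]
For $p>\mu$, this means that $\Psi_p$ vanishes to order at least $\mu$ on $Z_p$.

On the other hand, $\deg\Psi_p\le(C_1+C_2b)p+O(1)$. Here $C_1$ depends only on the $e_i$, and $C_2$ depends only on $T$ and $x$. The term $O(1)$ comes from the coefficients in $A$, and is independent of $p$. Lemma \ref{zeros} now gives
\[
\lim_{\mathcal U}p^{-d}\#Z_p\le C(C_1+C_2b)/\mu .
\]
Since $c$ is sparse, the same bound holds for all the zeros of $h_p$ in $\Fix(\sigma)$. Let $b\to\infty$, and then let $\epsilon\to0$.
\end{proof}

Now let $V_1,\dots,V_n$ be free modules with integrable connection on $T_{0,L}$, with connection matrices $N_{ij}$. Let $G$ be the differential Galois group of $\bigoplus V_j$ over $K$ at the point $\delta$, and let $\rho_j$ be its representation on the fibre of $V_j$. Thus the fibre at $\delta$ identifies the tensor category generated by the $V_j$ with the category of representations of $G$. The formation of $G$ commutes with extension of the field of constants \cite{Ka87}.

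\begin{lemma}\label{domain}
Suppose that $G$ is connected. Let $Y_j$ be matrices over $\Omega$ such that $\partial_iY_j+N_{ij}Y_j=0$ for all $i,j$. Let $B$ be the algebra generated by their entries, and let $y_j$ be the image of $Y_j$ over $B_\delta$.
\begin{enumerate}
\item[(a)] The ring $B_\delta$ is a domain, and $y_j\ne0$ whenever $Y_j\ne0$.
\item[(b)] Let $F$ be a polynomial over $k$ in the matrix entries. If $F(Y_1,\dots,Y_n)$ is not sparse, then
\[
F(\rho_1(\gamma)y_1,\dots,\rho_n(\gamma)y_n)=0
\]
identically in $\gamma\in G$, that is, in $K[G]\otimes_KB_\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The entries, together with $1$, generate a stable module $M$. Each column of $Y_j$ defines a morphism of connections $V_j^\vee\to M_K$. A nonzero morphism has nonzero fibre, which proves the second claim of (a). It also follows that all powers of $M_K$ lie in the tensor category generated by the $V_j$. So $G$ acts on the algebra $B_\delta$, and $\gamma$ sends $y_j$ to $\rho_j(\gamma)^{-1}y_j$.

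The $G$-stable ideals of $B_\delta$ correspond to the ideals of $B_K$ stable under the $\partial_i$, compatibly with products. Since $B_K$ is a domain, a product of nonzero $G$-stable ideals is nonzero. The finitely many minimal primes of $B_\delta$ are $G$-stable, because $G$ is connected, and some product of their powers is zero. One of them is therefore zero, which proves (a).

In (b), part (a) and Proposition \ref{stepanov} show that $F(y_1,\dots,y_n)=0$. Now apply the action of $G$.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{proofA}

We first recall the familiar congruences between $H_\alpha$, $f_\alpha$ and the truncated series.

\begin{lemma}\label{trunc}
Let $P_\alpha\in\fp[t]$ be the reduction of the terms of $f_\alpha$ of degree less than $p$. Then $H_\alpha(t)\equiv P_\alpha(t)$ for $t\in\fp^\times$, and $f_\alpha(t)\equiv P_\alpha(t)f_\alpha(t^p)\pmod p$.
\end{lemma}

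\begin{proof}
Put $a=(p-1)\alpha_i$ and $\chi=\omega^j$, where $0\le j\le p-2$. Expanding $(1-x)^{p-1-j}$ and summing over $x\in\fp$ gives
\[
\sum_x\omega^{j-a}(x)\,\omega^{-j}(1-x)\equiv-\binom aj\pmod p .
\]
Since $a\equiv-\alpha_i$, we obtain $p\binom{A_i\chi}{\chi}\equiv-(\alpha_i)_j/j!$. The coefficient of $t^{p-1}$ in $P_\alpha$ is zero, so the first claim follows.

For the second, note that $(\alpha_i)_j/j!=(-1)^j\binom{-\alpha_i}{j}$ for all $j$, and that $-\alpha_i=a+ap+ap^2+\cdots$ in $\Z_p$. Now apply Lucas's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Write $P_i$ for the truncation of $f_i$. If (a) fails, Theorem \ref{abd} gives $\prod f_i^{m_i}=q(t)\in\Q(t)$. Then $\prod P_i^{m_i}=q(t)/q(t^p)$ for large $p$. Hence
\[
\prod_{m_i>0}H_i(t)^{m_i}\equiv\prod_{m_i<0}H_i(t)^{-m_i}\pmod p
\]
for all but $O(1)$ values of $t$, and (b) fails.

Assume (a). We use Section \ref{prelim} with $T=\mathbb A^1\setminus\{0,1\}$, $x=t$ and $\Gamma=1$. Put $u=\sigma(t)=t^p$, so that $K=k(u)$. The series $f_i(t^p)$ has derivative zero modulo $p$. So by Lemma \ref{trunc}, $P_i$ satisfies the reduction of the hypergeometric equation of $f_i$, which has no singularity on $T$. Thus $1$, the $P_i$ and their derivatives generate a stable module. Let $B$ be the algebra which it generates.

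A sequence of polynomials as in (b) defines a nonzero $F\in k[t,z_1,\dots,z_r]$. By Proposition \ref{stepanov}, it suffices to show that $h=F(t,P_1,\dots,P_r)$ is not a zero divisor in $B_\delta$.

Expansion at $t=0$ embeds $\Omega$ in the ultraproduct $\Omega'$ of the fields $\fpb((t))$. The field of constants $K'$ of $\Omega'$ is the ultraproduct of the $\fpb((t^p))$. A rational function of degree $O(p)$ with zero derivative is a rational function of $t^p$ of bounded degree. So the field of constants of $\Frac B$ is $K$. By the Wronskian criterion, $\Frac B$ and $K'$ are linearly disjoint over $K$. Thus $B_K\otimes_KK'$ embeds in $\Omega'$.

Let $R\subset\Q((t))$ be the $\Q$-algebra generated by $t$, $1/(t-t^2)$, the $f_i$ and their derivatives. Reduction modulo $p$ gives a homomorphism $R\otimes_\Q K'\to\Omega'$, and we claim that it is injective. Let $g_1,\dots,g_m\in R$ be linearly independent over $\Q$. After multiplying by a power of $t$, we may assume that they are power series. They are independent modulo some fixed power of $t$. So for large $p$ their reductions are independent over $\fpb$ modulo $t^p$. A relation over $\fpb((t^p))$, scaled so that its coefficients are integral and not all divisible by $t^p$, would contradict this. The claim follows.

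By Lemma \ref{trunc}, $P_i=\kappa_if_i$ in $\Omega'$ for some nonzero $\kappa_i\in K'$. The two embeddings therefore have the same image, so $B_K\otimes_KK'\cong R\otimes_\Q K'$. Dividing by $t-u$, we get
\[
B_\delta\otimes_KK'\cong R\otimes_{\Q[t]}K'\subset\Frac(R)\otimes_{\Q(t)}K',
\]
where $t$ maps to $u\in K'$. The last ring is a free module over $\Q(t,f_1,\dots,f_r)\otimes_{\Q(t)}K'$. By (a), this is a localization of a polynomial ring over $K'$ in the variables $f_i$, and hence a domain. The image of $h$ is $F(u,\kappa_1f_1,\dots,\kappa_rf_r)$, a nonzero element of this domain. So $h$ is not a zero divisor.
\end{proof}

\section{Recent History: Frobenius Modulo $p$ in Families}\label{hist2}

For fixed $p$, the variation of the Newton polygon is governed by Grothendieck's specialization theorem.

\begin{theorem}[Grothendieck; see \cite{Ka79}]\label{groth}
In a smooth projective family over an irreducible variety of characteristic $p$, the Newton polygon of every fibre lies on or above that of the generic fibre, with equality on a dense open set.
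\end{theorem}

It follows that almost all fibres over $\mathbb F_{p^n}$ have the generic polygon as $n\to\infty$. This says nothing about $\fp$, because the complement of the open set has degree growing with $p$. For curves, Cais, Ellenberg and Zureick-Brown \cite{CEZ} proposed a random model for the $p$-divisible group of the Jacobian. The problem of a fixed fibre and varying $p$ is a different one, which we do not address. For Ramanujan's $\Delta$, a positive density of ordinary primes was obtained recently by Wang, Yi and Zhang \cite{WYZ}.

We use the following standard results.

\begin{theorem}[Deligne \cite{De0,De1}]\label{deligne}
Let $Y\to T$ be a smooth projective morphism of smooth varieties in characteristic zero. The Gauss--Manin connections $H^w_{\rm dR}(Y/T)$ are semisimple. They have regular singularities, so their differential Galois groups are the Zariski closures of their monodromy. Every global horizontal section is the restriction of a de Rham class on a smooth compactification of $Y$.
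\end{theorem}

\begin{theorem}[(a) Katz and Messing \cite{KM}, (b) Mazur \cite{Ma}]\label{crys}
\

$(a)$ For a smooth projective variety over a finite field, Frobenius has the same characteristic polynomial on crystalline and on $\ell$-adic cohomology.

$(b)$ Let $Y$ be smooth and projective over the Witt vectors of a perfect field, with torsion-free Hodge cohomology. Then $p^i$ occurs $h^{i,w-i}$ times among the elementary divisors of crystalline Frobenius on $H^w_{\rm dR}(Y)$.
\end{theorem}

\section{Proof of Theorem \ref{thmB}}\label{proofB}

Let $V$ be a finite direct sum of tensor products of exterior powers of Gauss--Manin connections of families over $S$. Choose a finite \'etale Galois cover $T\to S$, with group $\Gamma$, such that $V$ has connected monodromy group on every component of $T_\C$. To obtain one, descend the cover of $S_\C$ defined by the identity component to a number field, and take its Galois closure over $S_\Q$. If the monodromy group is already connected, take $T=S$.

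By Theorem \ref{deligne}, for a large enough number field $L$ we have
\begin{equation}\label{decomp}
V|_{T_0}=\bigoplus_jV_j\otimes C_j .
\end{equation}
Here the $V_j$ are pairwise nonisomorphic absolutely simple connections, and the $C_j$ are constant. The algebra of horizontal endomorphisms over $L$ is $E=\prod_j\End(C_j)$. The group $G$ of Lemma \ref{domain} is connected and reductive.

Call $S$ \emph{small} if it is affine with \'etale coordinates $x$, and the Gauss--Manin bundles and the $V_j$ are free. After enlarging $N$, finitely many small open sets cover $S$. Assume for now that $S$ is small, so that Section \ref{prelim} applies to $T$.

Let $\Phi$ be the matrix of crystalline Frobenius $\sigma_0^*V\to V$ on the $p$-adic completion of $S$. If $N_i$ are the connection matrices of $V$, then
\begin{equation}\label{horizontal}
\partial_i\Phi+N_i\Phi=p\,x_i^{p-1}\Phi\,\sigma(N_i)
\end{equation}
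for any twisted Frobenius $\sigma$. For $z\in\Fix(\sigma)$, the matrix $\Phi(z)$ is the Frobenius of the fibre over the image of $z$ in $S(\fp)$. By Poincar\'e duality, $p^\nu\Phi^{-1}$ is integral for some $\nu$ independent of $p$.

The next lemma is of a known type; see \cite{KT} for explicit bounds on the line.

\begin{lemma}\label{degree}
Fix $m\ge1$ and a regular function $a$ on $T$. Modulo $p^m$, the function $\sigma_0(a)$ and the entries of $\Phi$ have degree $O(p)$.
\end{lemma}

\begin{proof}
It suffices to treat $V=H^w_{\rm dR}(X/S)$, since the statement about $a$ takes care of changes of basis. As $\overline T\otimes\Z/p^m$ is Cohen--Macaulay, pole orders can be checked at the generic points of $D$ modulo $p$. They can also be checked after a flat base change which covers those points.

Fix a component $D'$ of $D_\Q$, and apply semistable reduction in characteristic zero \cite{KKMS} at its generic point. After spreading out, we obtain a smooth affine scheme $T'$ with \'etale coordinates $y_1,\dots,y_d$ and a flat map $T'\to\overline T$, with the following properties. The preimage of $D$ is $\{y_1=0\}$, and it dominates $D'$. The map is \'etale where $y_1\ne0$. The pullback of $X$ extends to a projective semistable family over $T'$ whose logarithmic de Rham cohomology is free.

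Let $\tau$ be the Frobenius lift $y_i\mapsto y_i^p$. By the functoriality of logarithmic crystalline cohomology \cite{Kato}, the $\tau$-linear Frobenius $\Phi_\tau$ preserves the completion of this free module. So $\Phi_\tau$, like $\tau$, multiplies pole orders along $y_1=0$ by at most $p$.

Where $y_1\ne0$ we also have the lift $\sigma_0$. For a section $v$ of $V$, the formula for a change of lift \cite{Ka73} reads
\[
\Phi_{\sigma_0}(v)=\sum_J\frac{(x^p-\tau(x))^J}{J!}\,\Phi_\tau(\nabla^Jv),
\]
where $\nabla^J$ denotes iterated differentiation with respect to $x$. If $p>m$, only the terms with $|J|<m$ survive modulo $p^m$. For a basis vector $v$, the sections $\nabla^Jv$ have pole orders independent of $p$. The functions $x_i^p-\tau(x_i)$ have pole order $O(p)$. This proves the bound for $\Phi$. The same formula for the trivial connection gives the bound for $\sigma_0(a)$.
\end{proof}

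\begin{prop}\label{blocks}
Let $p$ be large, and let $\sigma$ be a twisted Frobenius. In a basis adapted to \eqref{decomp}, Frobenius takes the summand $j$ to a summand $j^+$, where $j\mapsto j^+$ is a permutation, and does so by a matrix $\Phi_j\otimes c_j$. Here $c_j$ is a constant invertible matrix over $W[1/p]$, and $\Phi_j$ is integral. The reduction $Y_j$ of $\Phi_j$ modulo $p$ is nonzero, has degree $O(p)$, and has columns which are horizontal for $V_{j^+}$.
\end{prop}

\begin{proof}
Up to Tate twists, $V\otimes V^\vee$ is a sum of direct summands of the cohomology of fibre products of our families, compatibly with Frobenius. By Theorem \ref{deligne}, its horizontal sections over $T_\Q$ come from de Rham classes on smooth compactifications of the total spaces. For large $p$ these compactifications have good reduction, and restriction commutes with crystalline Frobenius. So Frobenius preserves the $\Q_p$-span of the horizontal sections. The group $\Gamma$ preserves it too. Restricting to $T_0$, we find that $e\mapsto\Phi\,\sigma(e)\,\Phi^{-1}$ is an automorphism of the $W[1/p]$-algebra $E\otimes W[1/p]$.

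This automorphism permutes the simple factors. By the Skolem--Noether theorem, it is induced by isomorphisms $c_j\colon C_j\to C_{j^+}$. In the adapted basis the elements of $E$ are constant matrices, and Frobenius has matrix $U^{-1}\Phi\,\sigma(U)$ for a fixed invertible matrix $U$ over $\OO$. As this matrix intertwines the two actions of $E$, its blocks have the form $\Phi_j\otimes c_j$.

Move powers of $p$ between the two factors so that $\Phi_j$ is integral and nonzero modulo $p$. Since $\Phi$ and $p^\nu\Phi^{-1}$ are integral, the least valuation of an entry of $c_j$ lies between $0$ and $\nu$. Lemma \ref{degree} with $m=\nu+1$ then bounds the degree of $Y_j$. Finally, \eqref{horizontal} gives
\[
\partial_i\Phi_j+N_{ij^+}\Phi_j=p\,x_i^{p-1}\Phi_j\,\sigma(N_{ij}),
\]
and the right side vanishes modulo $p$.
\end{proof}

\begin{prop}\label{valuation}
For $e\in E\otimes W[1/p]$, there is $m\in\Z\cup\{\infty\}$ such that $v_p(\Tr(e\Phi)(z))\ge m$ for every $z\in\Fix(\sigma)$, with equality for all but $o(p^d)$ of these points. The estimate is uniform in $\sigma$ and $e$.
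\end{prop}

\begin{proof}
Write $e=(e_j)$. At a fixed point, $U^{-1}\Phi\,\sigma(U)$ is conjugate to $\Phi$ by $U(z)$. So
\[
\Tr(e\Phi)(z)=\sum_{j=j^+}\lambda_j\Tr\Phi_j(z),\qquad\lambda_j=\Tr(e_jc_j).
\]
Let $m=\min v_p(\lambda_j)$. The inequality is clear, and so is the equality if $m=\infty$. Otherwise, let $\ell_j\in\fpb$ be the reduction of $p^{-m}\lambda_j$. Equality fails exactly at the zeros of $h=\sum_{j=j^+}\ell_j\Tr Y_j$.

Pass to an ultraproduct, in which the permutation $j\mapsto j^+$ is constant. If $h$ is not sparse, Lemma \ref{domain}(b) gives
\[
\sum_{j=j^+}\ell_j\Tr(\rho_j(\gamma)y_j)=0\qquad(\gamma\in G).
\]
The matrix coefficients of pairwise nonisomorphic absolutely irreducible representations are linearly independent. Hence $\ell_jy_j=0$ for every $j$ in the sum. But some $\ell_j$ is nonzero, and $y_j\ne0$ by Lemma \ref{domain}(a). So $h$ is sparse.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
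To a monomial $\prod z_i^{m_i}$, attach the connection $\bigotimes_i(\bigwedge^iH^w_{\rm dR}(X/S))^{\otimes m_i}$. Let $V$ be the sum of these over all monomials of degree at most $n$. Its monodromy group is connected, so $T=S$. Let $e$ act on each summand by the corresponding coefficient of $F$. By Theorem \ref{crys}(a),
\[
F(a_1(s),\dots,a_r(s))=\Tr(e\Phi)(s).
\]
Apply Proposition \ref{valuation} on each member of a finite cover of $S$ by small open sets. Any two of them have $(1+o(1))p^d$ points over $\fp$ in common, by the Lang--Weil estimate. So for large $p$ they all give the same $m$, and the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{thmC}}\label{proofC}

Frobenius may permute the summands in \eqref{decomp} nontrivially. The following lemma handles the resulting cycles.

\begin{lemma}\label{cycle}
Let $G$ be a connected reductive group over an algebraically closed field of characteristic zero. Let $\rho_j$, for $j\in\Z/l\Z$, be irreducible representations, and let $y_j$ be a nonzero linear map from the space of $\rho_j$ to that of $\rho_{j+1}$. Then
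\[
\gamma\longmapsto\Tr\bigl(\rho_0(\gamma)y_{l-1}\cdots\rho_2(\gamma)y_1\,\rho_1(\gamma)y_0\bigr)
\]
is not identically zero on $G$.
\end{lemma}

\begin{proof}
Let $\eta$ be a regular dominant cocharacter. The coefficient of the highest power of $c$ in $\rho_j(\eta(c))$ is the rank one projector $v_j\otimes v_j^*$ onto the highest weight line. Put $\gamma=\gamma_1\eta(c)\gamma_2$. The coefficient of the highest possible power of $c$ in the trace is
\[
\prod_j\bigl\langle v_{j+1}^*,\ \rho_{j+1}(\gamma_2)\,y_j\,\rho_j(\gamma_1)v_j\bigr\rangle .
\]
By irreducibility, each factor is a nonzero function of $(\gamma_1,\gamma_2)$. The variety $G\times G$ is irreducible, so the product is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Fix $i$ and take $V=\bigwedge^iH^w_{\rm dR}(X/S)$. The least slope of $V$ at a point is the height at $i$ of the Newton polygon of $H^w$. It suffices to show that this slope has its generic value at all but $o(p^d)$ points of $S(\fp)$. Discarding $O(p^{d-1})$ points, we may assume that $S$ is small.

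Each $s\in S(\fp)$ has a preimage $z\in T_0(\fpb)$, and $\sigma_0z=gz$ for some $g\in\Gamma$. Then $\sigma=g^{-1}\sigma_0$ is a twisted Frobenius fixing $z$. There are at most $|\Gamma|$ twisted Frobenius maps, so it suffices to treat the fixed points of one of them.

Use the notation of Proposition \ref{blocks}. To a cycle $(j_0,\dots,j_{l-1})$ of the permutation, attach $1/l$ times the least valuation of an eigenvalue of $c_{j_{l-1}}\cdots c_{j_0}$. Let $\lambda$ be the minimum of these numbers. Relabel a cycle which attains it as $(0,\dots,l-1)$.

First, all slopes at all closed points are at least $\lambda$. Indeed, let $z\in T_0(\fpb)$. Choose $n$, divisible by all the cycle lengths, with $\sigma^nz=z$. The image of $z$ in $S$ is defined over $\mathbb F_{p^n}$, and its $p^n$-power Frobenius has matrix
\[
\Phi(z)\Phi(\sigma z)\cdots\Phi(\sigma^{n-1}z).
\]
In the adapted basis this is block diagonal. Each block is the tensor product of an integral matrix with a constant matrix whose eigenvalues have valuation at least $n\lambda$. This proves the assertion. By Theorem \ref{groth}, the least slope at the generic point is also at least $\lambda$.

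Next let $z\in\Fix(\sigma)$. The $l$th power of Frobenius at $z$ has the diagonal block
\[
\bigl(\Phi_{l-1}(z)\cdots\Phi_0(z)\bigr)\otimes(c_{l-1}\cdots c_0).
\]
Put $h=\Tr(Y_{l-1}\cdots Y_0)$. If $h(z)\ne0$, then the first factor has a unit eigenvalue, and so $\lambda$ is a slope at $z$. By Theorem \ref{groth}, the least slope at $z$ and the least generic slope are then both equal to $\lambda$.

It remains to show that $h$ is sparse. Pass to an ultraproduct, in which the cycle is constant. By Lemma \ref{domain}(a), the $y_j$ are nonzero matrices over the domain $B_\delta$. If $h$ were not sparse, Lemma \ref{domain}(b) would contradict Lemma \ref{cycle} over an algebraic closure of $\Frac B_\delta$.
\end{proof}

\section{Point Count Corollaries}\label{cors}

We begin with two cases of Theorem \ref{thmA}. For $n\ge2$, the monodromy of the equation of $f_\alpha$ is irreducible and contains a nontrivial unipotent element \cite{BH}. So $f_\alpha$ is transcendental. Moreover, the series $\sum_j\binom{2j}{j}^nt^j$, for $n\ge2$, are algebraically independent over $\Q(t)$ \cite{ABD}.

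\begin{corollary}
If $n\ge2$, then $H_\alpha(t)$ lies in any given residue class modulo $p$ for only $o(p)$ values of $t$. If $H_{[n]}$ denotes the function with $n$ parameters equal to $\frac12$, then no nontrivial polynomial congruence modulo $p$ of bounded degree among $t,H_{[2]}(t),\dots,H_{[r]}(t)$ holds on a positive proportion of $\fp$ as $p\to\infty$.
\end{corollary}

The next result applies to any system of polynomial equations with parameters.

\begin{corollary}
Let $X\to S$ be any morphism of finite type. There is an integer $Q\ge1$ such that the proportion of $s\in S(\fp)$ with
\[
\#X_s(\fp)\equiv a\pmod{p^m}
\]
lies within $o(1)$ of a multiple of $1/Q$ as $p\to\infty$, uniformly in $a\in\Z$ and $m\ge1$.
\end{corollary}

\begin{proof}
By resolution of singularities over the function field of $S_\Q$, we may shrink $S$ so that $\#X_s(\fp)$ is a fixed integer combination of point counts of smooth projective families. Then $\#X_s(\fp)-a=\Tr(e\Phi)(s)$ for a fixed $V$ and a suitable $e$. Shrink $S$ further to make it small.

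Let $S_\sigma\subset S(\fp)$ be the image of $\Fix(\sigma)$, where $\sigma=g^{-1}\sigma_0$. The stabilizer $\Gamma_0$ of $T_0$ acts simply transitively on the fibres of $T_0\to S$. Hence any two of the sets $S_\sigma$ are equal or disjoint, and the fibres of $\Fix(\sigma)\to S_\sigma$ are orbits of the centralizer of $g$ in $\Gamma_0$. By the Lang--Weil estimate for a twist of $T_0$, we have $\#\Fix(\sigma)=(1+o(1))p^d$. So the distinct $S_\sigma$ partition $S(\fp)$ into sets whose densities are within $o(1)$ of multiples of $1/|\Gamma_0|$. By Proposition \ref{valuation}, the congruence holds on all of $S_\sigma$ or at only $o(p^d)$ of its points.
\end{proof}

For symplectic monodromy we can say exactly which congruences hold. Let $w$ be odd, and let $H^w$ have rank $2g$. List its Hodge slopes as $h_1\le\dots\le h_{2g}$, so that $i$ occurs $h^{i,w-i}$ times. For large $p$, Theorem \ref{crys} shows that
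\[
b_i(s)=a_i(s)/p^{h_1+\dots+h_i}
\]
is an integer.

\begin{corollary}\label{symplectic}
Suppose that the monodromy group is $\Sp_{2g}$. Uniformly in nonzero $F\in\fp[z_1,\dots,z_g]$ of bounded degree, only $o(p^d)$ points $s\in S(\fp)$ satisfy
\[
F(b_1(s),\dots,b_g(s))\equiv0\pmod p .
\]
\end{corollary}

\begin{proof}
Take $T=S$ small, with a symplectic basis of $H^w_{\rm dR}(X/S)$. By Theorem \ref{crys}(b), the matrix $p^{-(h_1+\dots+h_i)}\bigwedge^i\Phi$ is integral at every Teichm\"uller point, and hence is integral. Its reduction $Y_i$ has horizontal columns by \eqref{horizontal}, and has degree $O(p)$ by Lemma \ref{degree}. Also $b_i(s)\equiv\Tr Y_i(s)$.

Suppose that $F(\Tr Y_1,\dots,\Tr Y_g)$ is not sparse in some ultraproduct. Consider the element
\[
F\bigl(\Tr(\gamma Y_1),\Tr(\textstyle\bigwedge^2\gamma\cdot Y_2),\dots,\Tr(\bigwedge^g\gamma\cdot Y_g)\bigr)
\]
of $\Q[\Sp_{2g}]\otimes B$. By Lemma \ref{domain}(b), its finitely many coefficients in $B$ have zero image in $B_\delta$. By $(*)$, for almost all $p$ there is therefore a point $s\in S(\fp)$ at which it vanishes for every $\gamma\in\Sp_{2g}(\fpb)$.

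By the Cartan decomposition and Theorem \ref{crys}(b),
\[
\Phi(s)=k_1\,\mathrm{diag}(p^{h_1},\dots,p^{h_{2g}})\,k_2,\qquad k_1,k_2\in\Sp_{2g}(\Z_p).
\]
Take $\gamma=k_2^{-1}\,\mathrm{diag}(t_1,\dots,t_g,t_g^{-1},\dots,t_1^{-1})\,k_1^{-1}$. For $i\le g$, the $i$th trace becomes
\[
\Bigl(\prod_{h_j<h_i}t_j\Bigr)\cdot \mathrm e_{\,i-\#\{j\,:\,h_j<h_i\}}\bigl(t_j:h_j=h_i\bigr),
\]
where $\mathrm e_l$ is the $l$th elementary symmetric polynomial. Only $t_1,\dots,t_g$ occur, because $h_g<h_{g+1}$ when $w$ is odd. Every $t_j$ is algebraic over the field generated by these $g$ polynomials, so they are algebraically independent. Hence $F=0$, a contradiction.
\end{proof}

\begin{corollary}
Let $p\to\infty$.
\begin{enumerate}
\item[(a)] Fix $g\ge1$. For a proportion $1-o(1)$ of the monic squarefree $f\in\fp[x]$ of degree $2g+1$, the Jacobian $J$ of $y^2=f(x)$ satisfies $p\nmid\#J(\fp)$.
\item[(b)] Fix an odd integer $n\ge1$ and a degree at least $n+2$. Among smooth hypersurfaces $Y\subset\mathbb P^{n+1}$ of that degree over $\fp$, the proportion with $\#Y(\fp)\equiv a\pmod p$ is $o(1)$, uniformly in $a$.
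\end{enumerate}
\end{corollary}

\begin{proof}
In both cases the monodromy group is the full symplectic group \cite{AC,De2}. In (a) we have $\#J(\fp)\equiv1-b_1+\dots+(-1)^gb_g\pmod p$. In (b) we have $h_1=0$ and $\#Y(\fp)\equiv1-b_1\pmod p$. Apply Corollary \ref{symplectic}.
\end{proof}

\end{document}
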